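\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\title{Stable rationality and twisted intermediate Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{cons}{Construction}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[prop]{Question}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\ra}{\rightarrow}
\newcommand{\an}{\mathrm{an}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\IntJ}{\operatorname{IJ}}
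\newcommand{\Jac}{\operatorname{J}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\trop}{\operatorname{trop}}

\begin{document}

\begin{abstract}
We show that a quadratic twist of the intermediate Jacobian obstructs
\emph{stable} rationality of threefolds over $\bC(t)$ and $\bC((t))$,
when the Jacobian is sufficiently general and has dimension at least three.
This applies to the conic bundles of Benoist and Wittenberg and to Fano
threefolds of Picard rank one. It also shows that the Cremona involution
defined by a very general net of quadrics is not stably linearizable.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

For geometrically rational surfaces, the only known obstructions to stable
rationality come from rational points and from the Galois action on the
Picard group. Over $\bC((t))$ this is the whole story. By a theorem of
Colliot-Th\'el\`ene \cite{CT19}, such a surface $S$ is either rational or
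has $H^1(k',\Pic(\bar S))\neq 0$ over some finite extension $k'$, and in
the second case it is not stably rational.

Threefolds also have an intermediate Jacobian, which can obstruct
rationality in two ways even when the threefold is geometrically rational.
Spaces of curves may give nontrivial torsors under it. This is the
mechanism behind the rationality criteria for intersections of two quadrics
\cite{HT,BW23}. Or it may be a \emph{quadratic twist} of the Jacobian of a
curve without being a Jacobian, as discovered by Benoist and Wittenberg
\cite{BW20}. These arguments use factorizations of birational maps in
dimension three and do not survive multiplication by projective spaces.
The stably irrational examples of \cite{HT} and \cite{KP} are found
differently, by degenerating to singular varieties with Brauer-type
obstructions.

This paper concerns the second mechanism. Its basic instance is the conic
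bundle
\begin{equation}
\label{eqn:BW}
x^2-ay^2=f(u,v),
\end{equation}
where $f=0$ is a smooth plane curve of even degree $d\ge 4$ and $a$ is not
a square. Take $f$ with complex coefficients and $a=t$. Over $\bC((t))$ we
then obtain a threefold with rational points, whose geometric Picard group
is a permutation module and whose intermediate Jacobian has no nontrivial
torsors at all. After adjoining $\sqrt t$ it is rational and has good
reduction. It is not rational \cite{BW20}. Is it stably rational?

We prove that it is not, for very general $f$. Our main result,
Theorem~\ref{theo:main}, applies to every rationally connected threefold
over $\bC((t))$. If the intermediate Jacobian has a factor that is a
ramified quadratic twist of a sufficiently general abelian variety of
dimension at least three, then the threefold has no decomposition of the
diagonal. Jacobians of very general curves qualify. This yields a stable
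version of the criterion of Benoist and Wittenberg
(Corollary~\ref{coro:CG}). It decides stable rationality over $\bC(t)$ and
$\bC((t))$ for \eqref{eqn:BW} with $f$ very general, and for twists of very
general Fano threefolds in $\bP^3\times\bP^3$ defined by nets of quadrics
(Theorem~\ref{theo:examples}). The latter were shown to be irrational by
Kuznetsov and Prokhorov \cite{KP}. In equivariant terms, we find continuum
many stable conjugacy classes of involutions of rational threefolds with
only eight fixed points (Corollary~\ref{coro:cremona}). Obstructions to
ordinary conjugacy from intermediate Jacobians were developed in
\cite{CTT}.

The link between decompositions of the diagonal and curves in the
intermediate Jacobian is due to Voisin \cite{Voisin}. Engel, de Gaay
Fortman, and Schreieder \cite{EGFS} used it to prove that very general
cubic threefolds are not stably rational, by showing that the minimal curve
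class is not algebraic. For our threefolds that class \emph{is} algebraic
over the algebraic closure, and the issue is whether it descends. We reduce
this to a parity theorem for curves invariant under $-1$
(Theorem~\ref{theo:parity}). Its closest precursor is Diaz's result that
the integral Hodge conjecture fails for some Kummer threefolds \cite{Diaz}.
Diaz does not identify the offending class, and we need to do so. The use
of toric degenerations and monodromy goes back to Gabber \cite{Gabber} and
is central in \cite{EGFS}. Our argument is a count of fixed points. Each
degeneration imposes a parity condition on a symmetric curve, and together
these conditions force its class to be even.

Section~\ref{sect:background} introduces the threefolds. The parity theorem
is proved in Section~\ref{sect:symmetric}, and Voisin's argument is carried
out over nonclosed fields in Section~\ref{sect:diagonal}. We combine them
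in Section~\ref{sect:main}. Section~\ref{sect:applications} contains the
applications and describes the cases that remain open.

Ground fields have characteristic zero, and a bar denotes base change to an
algebraic closure. We suppress Tate twists.

\section{Geometric background}
\label{sect:background}

\subsection{Intermediate Jacobians}
\label{subsect:IJ}
Let $X$ be a smooth projective geometrically rationally connected threefold
over $k$. Put
$$H=H^3(\bar X,\bZ_2)/\text{torsion},$$
with its unimodular cup product pairing $\langle\,,\rangle_X$. We use the
following facts from \cite[\S 2]{BW20}.
\begin{itemize}
\item There is a principally polarized abelian variety $J=\IntJ(X)$ over
$k$, with a Galois-equivariant Abel--Jacobi isomorphism
$\CH^2(\bar X)_{\mathrm{alg}}\simeq J(\bar k)$.
\item The $2$-adic Tate module of $J$ is $H$, and the polarization is the
cup product, up to sign. By duality we also identify $H$ with
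$H^1(\bar J,\bZ_2)$.
\item Blowing up a smooth curve $C$ multiplies $J$ by the Jacobian
$\Jac(C)$.
\end{itemize}
If $W$ is a smooth projective curve over $k$, a cycle
$Z\in\CH^2(W\times X)$ induces a $k$-homomorphism $u:\Jac(W)\ra J$. The map
$u^*:H\ra H^1(\bar W,\bZ_2)$ agrees with $Z^*$ up to sign.

For an abelian variety $B$ over $k$ and $a\in k^\times$, we write $B^{(a)}$
for its twist by $-1$ along $k(\sqrt a)$. Likewise, a variety $Y$ with an
involution $\iota$ has a twist $Y^{(a)}$.

\subsection{Two families of threefolds}

\begin{cons}
\label{cons:conic}
Let $C=\{f=0\}\subset\bP^2$ be a smooth curve of even degree $d\ge4$. Let
$$Y=\{xy=fz^2\}\ra\bP^2$$
be the conic bundle in which $x/z$ and $y/z$ have weight $d/2$, and let
$\iota$ exchange $x$ and $y$. Then $Y^{(a)}$ is a smooth projective model
of \eqref{eqn:BW}.
\end{cons}

\begin{cons}
\label{cons:net}
Let $M_0,M_1,M_2$ be symmetric $4\times4$ matrices such that the quartic
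$C=\{\det(u_0M_0+u_1M_1+u_2M_2)=0\}$ is smooth. Let
$$Y=\{(p,q):p^TM_0q=p^TM_1q=p^TM_2q=0\}\subset\bP^3\times\bP^3,$$
and let $\iota$ exchange the factors. When $a$ is not a square, $Y^{(a)}$
is a smooth Fano threefold of Picard rank one, of type $X_{(3,3)}$ in
\cite{KP}.
\end{cons}

Every smooth complex quartic arises as in Construction~\ref{cons:net}. The
net of quadrics has eight distinct base points, which are the fixed points
of $\iota$. Either projection $Y\ra\bP^3$ blows up a copy of $C$, so
$\iota$ is a Cremona involution, the classical one sending a point to its
conjugate with respect to the net. See \cite[Ch.~6]{Dol} and
\cite[\S 2]{KP}.

\begin{prop}
\label{prop:twist}
In both constructions $Y$ is rational, the geometric Picard group of
$Y^{(a)}$ is a permutation module, and
$\IntJ(Y^{(a)})\simeq\Jac(C)^{(a)}$.
\end{prop}

\begin{proof}
In Construction~\ref{cons:conic}, projection to $[x:z]$ presents $Y$ as the
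blowup of a $\bP^1$-bundle over $\bP^2$ along $\{x=f=0\}\simeq C$. Let $E$
be the exceptional divisor and $h$ the pullback of a line, and put
$S^+=\{x=z=0\}$ and $S^-=\{y=z=0\}$. The divisor of $x/z$ gives
$$E+S^+-S^-\sim (d/2)h.$$
Hence $h,S^+,S^-$ is a basis of $\Pic(\bar Y)$, permuted by $\iota$. In
Construction~\ref{cons:net}, the two hyperplane classes form such a basis.
In both cases $Y$ is rational and $\IntJ(Y)\simeq\Jac(C)$.

It remains to show that $\iota$ acts by $-1$ on $H^3$, which has rank $2g$,
where $g$ is the genus of $C$. In the first case the trace of $\iota$ on
even cohomology is $4$, and the fixed locus is the double plane branched
along $C$, of Euler characteristic $4+2g$. In the second case these numbers
are $2$ and $8$. By the Lefschetz formula the trace on $H^3$ is $-2g$.
\end{proof}

\section{Symmetric curves on abelian varieties}
\label{sect:symmetric}

In this section $A$ is a principally polarized complex abelian variety of
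dimension $g$. We regard $V=A[2]$ as a symplectic space over $\bF_2$, via
the Weil pairing.

\subsection{Toric subgroups}
\label{subsect:toric}
Choose a nontrivial nonarchimedean absolute value on the abstract field
$\bC$, with residue characteristic different from two. Its completion
$\Omega$ is algebraically closed. Suppose that $A_\Omega$ has totally
degenerate reduction. Then
$$A_\Omega^{\an}=T^{\an}/\Lambda,$$
where $T=\mathbb G_m^g$ and the tropicalization $T^{\an}\ra\bR^g$ maps
$\Lambda$ isomorphically onto a lattice \cite{BL}. The image $L\subset V$
of $T[2]$ is Lagrangian, by the orthogonality theorem
\cite[IX.2.4]{SGA7}. We call the subgroups obtained in this way
\emph{toric}, and consider the condition
\begin{equation}
\tag{L}
\text{every Lagrangian subgroup of $A[2]$ is toric.}
\end{equation}

\begin{prop}
\label{prop:criterion}
Suppose that $A$ is defined over a subfield $F\subset\bC$ and that
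\begin{itemize}
\item $\Gal(\bar F/F)$ acts on $V$ through the full symplectic group;
\item $A$ has totally degenerate reduction at some discrete valuation of
$F$ of residue characteristic different from two.
\end{itemize}
Then $A$ satisfies {\rm(L)}.
\end{prop}

\begin{proof}
Extend the absolute value to $\bC$. This gives one toric subgroup.
Automorphisms of $\bC$ over $F$ carry toric subgroups to toric subgroups,
and they act transitively on Lagrangians.
\end{proof}

\begin{exam}
\label{exam:general}
Condition (L) holds for the Jacobians of the following curves.
\begin{enumerate}
\item A plane curve of even degree $d\ge4$ whose coefficients are
algebraically independent over $\bQ$. The monodromy is the full symplectic
group \cite[Th.~4]{Beauville}. The generic curve specializes to $d$ lines
in general position, a stable curve with rational components.
\item A very general curve of genus $g\ge3$, for the same two reasons.
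\item A smooth plane quartic over $\bQ$ with Galois group
$\operatorname{Sp}_6(\bF_2)$ on $\Jac(C)[2]$, which reduces modulo an odd
prime to $u_0u_1u_2(u_0+u_1+u_2)=0$. Such curves exist by Hilbert
irreducibility with a congruence condition.
\end{enumerate}
\end{exam}

\subsection{Fixed points and homology}
Let $D$ be a smooth connected projective complex curve with a nontrivial
involution $\iota$, and let $\phi:D\ra A$ be a morphism with
$\phi\circ\iota=-\phi$. Fixed points of $\iota$ map to $V$. For a function
$r:V\ra\bF_2$, put
$$I(r)=\sum_{P\in D^\iota}r(\phi(P))\in\bF_2.$$
We identify $H^1(A,\bF_2)$ with the space $V^\vee$ of linear functions on
$V$.

\begin{lemm}
\label{lemm:topology}
For $x,y\in V^\vee$ we have
$$\int_D\phi^*(x\cup y)=I(xy),$$
where $xy$ is the pointwise product.
\end{lemm}

\begin{proof}
Lift $x$ and $y$ to integral classes. These define a homomorphism
$A\ra(\bR/\bZ)^2$, and composing with $\phi$ gives a smooth map
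$$\psi:D\ra(\bR/\bZ)^2,\qquad \psi\circ\iota=-\psi.$$
The left side is the degree of $\psi$ modulo two. The right side counts the
fixed points of $\iota$ lying over $w=(\frac12,\frac12)$.

We perturb $\psi$ equivariantly so that $w$ becomes a regular value. Near a
fixed point over $w$, source and target are both modeled on $\bR^2$ with
the action of $-1$. Adding a small general multiple of the identity, cut
off by an invariant bump function, makes $\psi$ a local diffeomorphism
there. Away from the fixed points the action is free, so the usual
transversality argument applies on the quotient. An equivariant
perturbation does not change the images of the fixed points. Now
$\psi^{-1}(w)$ is a finite $\iota$-invariant set, so its cardinality has
the parity of its number of fixed points.
\end{proof}

\subsection{Fixed points and degenerations}

\begin{lemm}
\label{lemm:degeneration}
Let $L\subset V$ be toric. Each coset of $L$ is the image of an even number
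of fixed points of $\iota$. Equivalently, $I(r)=0$ for every function $r$
that is constant on cosets of $L$.
\end{lemm}

\begin{proof}
We work with Berkovich spaces over the field $\Omega$ defining $L$.
Tropicalization induces a continuous map
$$\trop:A^{\an}\ra\bR^g/\trop(\Lambda),$$
which commutes with $-1$ and is a homomorphism on $\Omega$-points. Its
kernel on $V$ is $L$. Indeed, an element of this kernel lifts to some
$z\in T(\Omega)$ with $\trop(z)=0$, and then $z^2\in\Lambda$ forces
$z^2=1$.

The map $-1$ has finitely many fixed points on a real torus. Hence
$\trop\circ\phi$ is constant on every connected subset of $D^{\an}$ that is
fixed pointwise by $\iota$. It therefore suffices to distribute the points
of $D^\iota$ among disjoint connected subsets of this kind, with an even
number in each.

Put $D'=D/\iota$ and write $\bC(D)=\bC(D')(\sqrt h)$. Choose a skeleton
$\Sigma\subset D'^{\an}$, completed by rays ending at the zeros and poles
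of $h$. The slope formula \cite[Th.~5.15]{BPR} says that:
\begin{itemize}
\item $-\log|h|$ is affine with integer slope on each edge of $\Sigma$;
\item on the ray to a point $b$, its slope is the order of $h$ at $b$;
\item at a point of type two, its outgoing slopes are the orders of the
reduction of a suitable scalar multiple of $h$, and they sum to zero.
\end{itemize}
Let $\Sigma_{\mathrm{odd}}$ be the union of the closed edges and rays of
odd slope. This is a finite graph, whose vertices of odd valence are
exactly the branch points of $D\ra D'$. So each of its connected components
contains an even number of branch points.

At a type two point on an edge of odd slope, the reduction of the scaled
function $h$ has a zero or pole of odd order. Thus $h$ is not a square in
the completed residue field, and the point has a single preimage in
$D^{\an}$. Such points are dense in $\Sigma_{\mathrm{odd}}$, and the image
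of the fixed locus of $\iota$ is closed. Hence every point of
$\Sigma_{\mathrm{odd}}$ has a single preimage. By compactness, the preimage
of $\Sigma_{\mathrm{odd}}$ maps homeomorphically onto it, and it is fixed
pointwise by $\iota$. Its connected components are the required subsets.
\end{proof}

\subsection{An identity for Lagrangians}
The next computation is in the spirit of Mermin's parity proofs of the
Kochen--Specker theorem \cite{Mermin}. We give $V^\vee$ the induced
symplectic form.

\begin{lemm}
\label{lemm:identity}
Assume $g\ge3$. Let $U$ be the space of functions $V\ra\bF_2$ spanned by
those that are constant on the cosets of some Lagrangian. Then $U$ contains
$xy$ for all $x,y\in V^\vee$.
\end{lemm}

\begin{proof}
Pairwise orthogonal linear functions vanish on a common Lagrangian, so
their product lies in $U$. This settles the case where $x$ and $y$ are
orthogonal.

Let $(x_1,y_1;x_2,y_2;x_3,y_3)$ be part of a symplectic basis. The
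functions $x_1$, $x_2+y_3$, and $x_3+y_2$ are pairwise orthogonal.
Expanding their product and discarding $x_1x_2x_3$ and $x_1y_2y_3$, which
lie in $U$, we get
$$x_1(x_2y_2+x_3y_3)\in U.$$
The same argument applies to
$$(x_2,y_2;\,x_1,y_1;\,x_3,y_3)\quad\text{and}\quad
(x_1+x_2,y_1;\,x_2,y_1+y_2;\,x_3,y_3),$$
and gives
$$x_2(x_1y_1+x_3y_3)\in U,\qquad
(x_1+x_2)\bigl(x_2(y_1+y_2)+x_3y_3\bigr)\in U.$$
Since $x_2^2=x_2$ as functions, these three elements of $U$ sum to
$x_2y_1+x_2y_2$. But $x_2y_1\in U$, so $x_2y_2\in U$. Any nonorthogonal
pair can be taken as $(x_2,y_2)$.
\end{proof}

The three lemmas combine as follows.

\begin{theo}
\label{theo:parity}
Let $A$ be a principally polarized complex abelian variety of dimension at
least three satisfying {\rm(L)}. Every one-cycle on $A$ that is invariant
under $-1$ has class in $2H_2(A,\bZ)$.
\end{theo}

\begin{proof}
An invariant cycle is a combination of cycles $R+(-1)_*R$ and of invariant
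irreducible curves. The former have even class, because $-1$ acts trivially
on $H_2$. The normalization of an invariant irreducible curve is a map
$\phi:D\ra A$ as above. By (L) and Lemma~\ref{lemm:degeneration}, $I$
vanishes on $U$. Lemmas~\ref{lemm:identity} and~\ref{lemm:topology} then
show that $\phi_*[D]$ pairs to zero with every $x\cup y$. These classes
span $H^2(A,\bF_2)$.
\end{proof}

\begin{rema}
A hyperelliptic curve, embedded in its Jacobian using a Weierstrass point,
is invariant under $-1$ and has primitive class. So the theorem fails in
dimension two, and in higher dimensions hyperelliptic Jacobians never
satisfy (L).
\end{rema}

\section{Curves via decomposition of the diagonal}
\label{sect:diagonal}

We retain the notation of Section~\ref{subsect:IJ}. Consider identities
\begin{equation}
\label{eqn:diagonal}
\Delta_X=\Xi+Z\in\CH^3(X\times X),
\end{equation}
where $Z$ is supported on $D\times X$ for a divisor $D\subset X$. A
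\emph{decomposition of the diagonal} is the case $\Xi=X\times z$, with $z$
a zero-cycle of degree one. Stably rational and retract rational varieties
admit one \cite[\S 1]{CTP}, and its existence is preserved by extension of
the ground field.

The following is the argument of \cite[Th.~3.1]{Voisin}, keeping track of
fields of definition.

\begin{prop}
\label{prop:voisin}
Given \eqref{eqn:diagonal}, there exist connected smooth projective curves
$W_s$ over $k$, $k$-homomorphisms $u_s:\Jac(W_s)\ra J$, and integers $n_s$
such that
$$\langle\alpha,\beta\rangle_X=
\sum_s n_s\int_{\bar W_s}u_s^*\alpha\cup u_s^*\beta$$
for all $\alpha,\beta\in H$ annihilated by $\Xi^*$.
\end{prop}

\begin{proof}
Choose a birational $k$-morphism $\pi:X'\ra X$, with $X'$ smooth and
projective, such that $\pi^{-1}(D)$ is a normal crossings divisor with
smooth components $e_i:D_i\hookrightarrow X'$. The pullback of $Z$ to
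$X'\times X$ is supported on $\pi^{-1}(D)\times X$. It therefore equals
$\sum_i(e_i\times\mathrm{id})_*Z_i$ for some $Z_i\in\CH^2(D_i\times X)$.

Put $\alpha_i=Z_i^*\alpha$ and $\beta_i=Z_i^*\beta$, in
$H^1(\bar D_i,\bZ_2)$. Modulo torsion we have
$\pi^*\alpha=\sum_ie_{i*}\alpha_i$, and similarly for $\beta$. Hence
$$\langle\alpha,\beta\rangle_X=
\sum_i\int_{\bar D_i}\alpha_i\beta_i\,c_1(N_{D_i/X'})+
\sum_{i<j}\int_{\bar D_i\cap\bar D_j}(\alpha_i\beta_j+\alpha_j\beta_i).$$
In the first sum, represent $c_1(N_{D_i/X'})$ by a difference of smooth
curves defined over $k$. In the second, write
$$\alpha_i\beta_j+\alpha_j\beta_i=
(\alpha_i+\alpha_j)(\beta_i+\beta_j)-\alpha_i\beta_i-\alpha_j\beta_j.$$
Every term is now $\pm\int_{\bar W}Z'^*\alpha\cup Z'^*\beta$, where $W$ is
a smooth projective curve over $k$ and $Z'$ is the restriction of $Z_i$ or
$Z_i+Z_j$ to $W\times X$. Split $W$ into its connected components over $k$
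and take the homomorphisms induced by $Z'$.
\end{proof}

\section{Irrationality via twisted Jacobians}
\label{sect:main}

In this section $K=\bC((t))$.

\subsection{Curves on a ramified twist}

\begin{prop}
\label{prop:even}
Let $B$ be a principally polarized abelian variety over $K$ of dimension at
least three. Assume that $B^{(t)}$ has good reduction, with closed fiber
$A$ satisfying {\rm(L)}.
\begin{enumerate}
\item We have $H^1(K,B)=0$.
\item Let $W$ be a connected smooth projective curve over $K$ and
$u:\Jac(W)\ra B$ a $K$-homomorphism. Then
$\int_{\bar W}u^*\alpha\cup u^*\beta$ is even for all
$\alpha,\beta\in H^1(\bar B,\bZ_2)$.
\end{enumerate}
\end{prop}

\begin{proof}
The Galois group of $K$ is $\widehat\bZ$, and it acts trivially on the
torsion of $B^{(t)}$. So a generator acts by $-1$ on
$B(\bar K)_{\mathrm{tors}}$. The group $H^1(K,B)$ is a quotient of
$$H^1(K,B(\bar K)_{\mathrm{tors}})=
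B(\bar K)_{\mathrm{tors}}/2B(\bar K)_{\mathrm{tors}}=0.$$
This proves (1).

For (2), let $n$ be the number of components of $\bar W$. The Galois group
permutes them transitively and multiplies $\alpha$ and $\beta$ by the same
sign. So all components contribute equally to the integral, and we may
assume that $n$ is odd. The components are defined over $\bC((t^{1/n}))$,
where $t$ equals the uniformizer up to squares. Passing to this field
preserves the hypotheses, so we may assume $n=1$.

Push the torsor $\Pic^1(W)$ forward along $u$. The resulting torsor is
trivial by (1). We obtain a $K$-morphism $w:W\ra B$ that induces $u^*$ on
$H^1$. It suffices to show that the cycle $R=w_*[W]$ has even class.

Let $\cA$ be the abelian scheme over $\bC[[t]]$ extending $B^{(t)}$, and
let $\cA'$ be its base change to $\bC[[\sqrt t]]$. Let $\sigma$ be the
involution of $\cA'$ that combines $-1$ with $\sqrt t\mapsto-\sqrt t$. The
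generic fiber of $\cA'$ is $B_{K(\sqrt t)}$, and $\sigma$ is its descent
involution. Thus the closure of $R_{K(\sqrt t)}$ in $\cA'$ is invariant
under $\sigma$. On the closed fiber, $\sigma$ acts by $-1$. So the
specialization of $R$ is a one-cycle on $A$ invariant under $-1$, and its
class is even by Theorem~\ref{theo:parity}. Specialization is compatible
with cycle classes \cite[\S 20.3]{Fulton}, so the class of $R$ is even as
well.
\end{proof}

\subsection{The obstruction}

\begin{theo}
\label{theo:main}
Let $X$ be a smooth projective geometrically rationally connected threefold
over $K$. Suppose that $\IntJ(X)$ has a principally polarized factor $B$ of
dimension at least three such that $B^{(t)}$ has good reduction, with
closed fiber satisfying {\rm(L)}. Then:
\begin{enumerate}
\item $X$ has no decomposition of the diagonal, and hence is neither stably
rational nor retract rational over $K$;
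\item if $X$ is stably birational over $K$ to a smooth projective threefold
$X'$, then $\Hom(\bar B,\IntJ(\bar X'))\neq0$.
\end{enumerate}
\end{theo}

\begin{proof}
The factor $B$ gives an orthogonal summand $H_B=H^1(\bar B,\bZ_2)$ of $H$.
The pairing on it is unimodular, so there are $\alpha,\beta\in H_B$ with
$\langle\alpha,\beta\rangle_X$ odd.

We claim that there is no identity \eqref{eqn:diagonal} in which $\Xi^*$
annihilates $H_B$. Otherwise, apply Proposition~\ref{prop:voisin} and
compose each $u_s$ with the projection $J\ra B$. By
Proposition~\ref{prop:even}, every term of the resulting expression for
$\langle\alpha,\beta\rangle_X$ is even. This is a contradiction.

Assertion (1) follows, since $(X\times z)^*$ vanishes on $H$.

For (2), a stable birational equivalence gives correspondences $\Gamma$
from $X$ to $X'$ and $\Gamma'$ from $X'$ to $X$ such that
$\Xi=\Gamma'\circ\Gamma$ is the identity on $\CH_0(X_F)$ for every
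extension $F/K$ \cite[Ex.~16.1.11]{Fulton}. Applied to the generic point,
this yields \eqref{eqn:diagonal}. The action of $\Gamma'^*$ on $H$ is
induced by a homomorphism $\IntJ(\bar X)\ra\IntJ(\bar X')$. If
$\Hom(\bar B,\IntJ(\bar X'))=0$, then $\Gamma'^*$ annihilates $H_B$, and so
does $\Xi^*$. This contradicts the claim.
\end{proof}

The intermediate Jacobian of a rational threefold is the Jacobian of a
curve over the ground field \cite[Cor.~2.8]{BW20}. In the following range,
stable rationality already suffices.

\begin{coro}
\label{coro:CG}
Let $X$ be a smooth projective geometrically rational threefold over $K$.
Suppose that $\IntJ(X)$ has potentially good reduction, with limit the
Jacobian of a very general curve $C_0$ of genus at least three. If $X$ is
stably rational, then $\IntJ(X)$ is the Jacobian of a curve over $K$.
\end{coro}

\begin{proof}
The polarized variety $\IntJ(\bar X)$ is a product of Jacobians, and it is
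indecomposable because its limit is. By the Torelli theorem over nonclosed
fields \cite{Serre}, $\IntJ(X)\simeq\Jac(C)^{(a)}$ for a curve $C$ over $K$
and some $a\in\{1,t\}$. The stable limit of $C$ is $C_0$. Since $C_0$ has
no nontrivial automorphisms, $C$ has good reduction over $K$.
Theorem~\ref{theo:main} and Example~\ref{exam:general}(2) now exclude
$a=t$.
\end{proof}

\section{Conic bundles and Fano threefolds}
\label{sect:applications}

\subsection{Stable rationality}

\begin{theo}
\label{theo:examples}
Let $Y$ be a complex threefold as in Construction~\ref{cons:conic}
or~\ref{cons:net}, such that $\Jac(C)$ satisfies {\rm(L)}. This holds when
$Y$ is very general. Let $k$ be $\bC(t)$ or $\bC((t))$ and let
$a\in k^\times$. The following are equivalent:
\begin{enumerate}
\item $a$ is a square;
\item $Y^{(a)}$ is rational over $k$;
\item $Y^{(a)}$ is stably rational over $k$;
\item $Y^{(a)}$ has a decomposition of the diagonal.
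\end{enumerate}
\end{theo}

\begin{proof}
Very general members satisfy (L) by Example~\ref{exam:general}(1), since
nets of quadrics dominate the space of quartics. The implications
$(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$ are clear. If $a$ is not a
square, it has odd order at some place of $k$. After completing there, we
may assume $k=\bC((t))$ and $a=t$. By Proposition~\ref{prop:twist},
Theorem~\ref{theo:main} applies with $B=\Jac(C)^{(t)}$.
\end{proof}

\begin{rema}
The threefolds $Y^{(a)}$ have rational points, coming from the fixed points
of $\iota$. Over $\bC((t))$ their intermediate Jacobians have no nontrivial
torsors, by Proposition~\ref{prop:even}(1).

The coefficients need not be constant. The same proof works over the
function field of any complex curve, provided there is a place where $a$
has odd order and $C$ has good reduction with Jacobian satisfying (L).
Example~\ref{exam:general}(3) gives quartics $f$ with rational coefficients
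for which $x^2-ty^2=f$ is not stably rational, even over $\bC((t))$.
\end{rema}

\subsection{Involutions}
Two involutions of rational threefolds are \emph{stably conjugate} if they
become equivariantly birational after multiplication by a projective space
with trivial action. An involution is \emph{stably linearizable} if such a
product is equivariantly birational to a linear action on projective space.

\begin{coro}
\label{coro:cremona}
The Cremona involution of $\bP^3$ defined by a very general net of quadrics
is not stably linearizable. If it is stably conjugate to the involution of
another net with smooth discriminant, then the two discriminant quartics
have isogenous Jacobians. In particular, these involutions form continuum
many stable conjugacy classes.
\end{coro}

\begin{proof}
Twist by $\bC((\sqrt t))/\bC((t))$. Linear actions twist to projective
spaces, by Hilbert's Theorem~90, so the first assertion follows from
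Theorem~\ref{theo:examples}. Stably conjugate actions have stably
birational twists. The Jacobian of a very general quartic is simple, so the
second assertion follows from Theorem~\ref{theo:main}(2). Finally, an
isogeny class contains the Jacobians of only countably many quartics.
\end{proof}

\subsection{Open cases}
We do not obtain a criterion for every member of these families. The proof
needs both a ramified place and an abelian variety that degenerates in many
ways. It says nothing about twists by unramified extensions, about finite
fields, or about curves whose Jacobians have potentially good reduction
everywhere, such as the Fermat quartic.

\begin{ques}
Is there a smooth complex quartic $f$ for which $x^2-ty^2=f$ is stably
rational over $\bC((t))$? The proof of Theorem~\ref{theo:main} shows that
its Jacobian would contain a curve invariant under $-1$ whose class is not
divisible by two.
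\end{ques}

\begin{thebibliography}{EGFS25}

\bibitem[BPR13]{BPR}
M.~Baker, S.~Payne, and J.~Rabinoff.
On the structure of non-Archimedean analytic curves.
In \emph{Tropical and non-Archimedean geometry}, Contemp. Math. 605,
93--121, 2013.

\bibitem[Bea86]{Beauville}
A.~Beauville.
Le groupe de monodromie des familles universelles d'hypersurfaces et
d'intersections compl\`etes.
In \emph{Complex analysis and algebraic geometry}, Lecture Notes in Math.
1194, 8--18, 1986.

\bibitem[BW20]{BW20}
O.~Benoist and O.~Wittenberg.
The Clemens--Griffiths method over non-closed fields.
\emph{Algebr. Geom.}, 7(6):696--721, 2020.

\bibitem[BW23]{BW23}
O.~Benoist and O.~Wittenberg.
Intermediate Jacobians and rationality over arbitrary fields.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 56(4):1029--1084, 2023.

\bibitem[BL91]{BL}
S.~Bosch and W.~L\"utkebohmert.
Degenerating abelian varieties.
\emph{Topology}, 30:653--698, 1991.

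\bibitem[CTT24]{CTT}
T.~Ciurca, S.~Tanimoto, and Yu.~Tschinkel.
Intermediate Jacobians and linearizability.
arXiv:2403.06047.

\bibitem[CT02]{Gabber}
J.-L. Colliot-Th\'el\`ene.
Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees, with an
appendix by O.~Gabber.
\emph{Enseign. Math.}, 48:127--146, 2002.

\bibitem[CT19]{CT19}
J.-L. Colliot-Th\'el\`ene.
Surfaces stablement rationnelles sur un corps quasi-fini.
\emph{Izv. Math.}, 83, 2019.

\bibitem[CTP16]{CTP}
J.-L. Colliot-Th\'el\`ene and A.~Pirutka.
Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 49(2):371--397, 2016.

\bibitem[Dia19]{Diaz}
H.~A. Diaz.
On the unramified cohomology of certain quotient varieties.
arXiv:1906.06598.

\bibitem[Dol12]{Dol}
I.~Dolgachev.
\emph{Classical algebraic geometry: a modern view}.
Cambridge University Press, 2012.

\bibitem[EGFS25]{EGFS}
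P.~Engel, O.~de~Gaay Fortman, and S.~Schreieder.
Matroids and the integral Hodge conjecture for abelian varieties.
arXiv:2507.15704.

\bibitem[Ful98]{Fulton}
W.~Fulton.
\emph{Intersection theory}. Second edition, Springer, 1998.

\bibitem[HT21]{HT}
B.~Hassett and Yu.~Tschinkel.
Rationality of complete intersections of two quadrics over nonclosed
fields, with an appendix by J.-L. Colliot-Th\'el\`ene.
\emph{Enseign. Math.}, 67:1--44, 2021.

\bibitem[KP21]{KP}
A.~Kuznetsov and Yu.~Prokhorov.
Rationality over non-closed fields of Fano threefolds with higher geometric
Picard rank.
arXiv:2103.02934.

\bibitem[Mer93]{Mermin}
N.~D. Mermin.
Hidden variables and the two theorems of John Bell.
\emph{Rev. Modern Phys.}, 65:803--815, 1993.

\bibitem[Ser01]{Serre}
J.-P. Serre.
Appendix to K.~Lauter, Geometric methods for improving the upper bounds on
the number of rational points on algebraic curves over finite fields.
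\emph{J. Algebraic Geom.}, 10:19--36, 2001.

\bibitem[SGA7]{SGA7}
A.~Grothendieck.
\emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}.
Lecture Notes in Math. 288, Springer, 1972.

\bibitem[Voi17]{Voisin}
C.~Voisin.
On the universal $\mathrm{CH}_0$ group of cubic hypersurfaces.
\emph{J. Eur. Math. Soc.}, 19:1619--1653, 2017.

\end{thebibliography}

\end{document}
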